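\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Sch}{\mathbf{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frj}{\mathfrak{j}}
\newcommand{\frm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Prob}{Prob}
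\DeclareMathOperator{\GL}{GL}

\title{Symbolic Powers and the Logarithm of the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Our aim is to prove that the uniform containment theorem for symbolic powers holds with a coefficient much smaller than the codimension, unless the degree of the subvariety is exponentially large. For curves, and so for finite subsets of projective space, a multiple of the logarithm of the degree always suffices.

Fix a smooth complex variety $X$, locally closed in a projective space, and a reduced closed subscheme $Z\subsetneq X$ with ideal sheaf $\frq$. The symbolic power $\frq^{(m)}$ consists of the functions of order $\ge m$ along every component of $Z$. Given positive integers $e,w,d$, we say that $Z$ has \emph{type} $(e,w,d)$ if its components have codimension $\le e$ in $X$ and dimension $\le w$, and the degrees of their closures add up to at most $d$. Ein, Lazarsfeld and Smith \cite{ELS} proved that
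\begin{equation}\label{eq.ELS}
\frq^{(em)}\subseteq\frq^m\quad\text{for all } m\ge1 .
\end{equation}
This was extended to all regular rings in \cite{HH}, \cite{MS}, \cite{Mur}, and Johnson \cite{Joh} refined it to
\begin{equation}\label{eq.Joh}
\frq^{(a_1+\dots+a_r+r(e-1))}\subseteq\frq^{(a_1)}\cdots\frq^{(a_r)} .
\end{equation}
Bocci and Harbourne \cite{BH} showed that no coefficient smaller than $e$ works in \eqref{eq.ELS} for all $Z$ of given dimension and codimension. Harbourne's proposed improvement $\frq^{(em-e+1)}\subseteq\frq^m$ can also fail \cite{DST}. Recently Bisui, H\`a and Mahato \cite{BHM} proved that when $e\ge 2$, each individual $Z$ admits some coefficient strictly less than $e$. Their theorem does not estimate it.

Our first result gives an estimate, with no hypothesis on the singularities of $Z$. Logarithms are natural unless a base is indicated.

\begin{thmA}
Let $Z$ have type $(e,w,d)$, and put
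\[ \nu=\min\{e,w\},\qquad s=\Big\lceil\,2\sqrt{\nu\log(11d)}+4\log(11d)\,\Big\rceil . \]
Then $\frq^{(a+b+2s)}\subseteq\frq^{(a)}\cdot\frq^{(b)}$ for all $a,b\ge1$. In particular
\[ \frq^{((2s+1)m-2s)}\subseteq\frq^m\quad\text{for all } m\ge1 . \]
\end{thmA}

Thus when the degree is polynomial in $e$, the coefficient in \eqref{eq.ELS} drops to $O(\sqrt{e\log e})$, and to $O(\log e)$ if in addition $\dim Z$ is bounded. For the homogeneous ideal of any $d$ points in any projective space it is at most $12\log(11d)$. It also follows that a counterexample to Harbourne's containment must have degree exponential in $e$.

A gain by a constant factor persists for every exponential bound on the degree. For $d\ge2$, let $\sigma=\sigma(e,w,d)$ be the unique solution in $(0,e)$ of
\[ d\,\Big(1-\frac{\sigma}{e}\Big)^{e}\Big(1+\frac{\sigma}{w}\Big)^{w}=1 . \]
Since $1\le(1+\sigma/w)^w\le 3^e$, one has
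\begin{equation}\label{eq.sigma}
e\,(1-d^{-1/e})\ \le\ \sigma\ \le\ e\,\big(1-\tfrac13d^{-1/e}\big).
\end{equation}

\begin{thmB}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that if $Z$ has type $(e,w,d)$ with $e,d\ge C_\varepsilon$, then
\[ \frq^{(\lceil(1+\varepsilon)\sigma m\rceil)}\subseteq\frq^m\quad\text{for all } m\ge1 . \]
For fixed $w$ one has $\sigma\sim e\,(1-d^{-1/e})$ as $e,d\to\infty$.
\end{thmB}

These bounds are optimal in several senses. Let $c(e,w,d)$ be the infimum of the real numbers $c$ such that $\frq^{(\lceil cm\rceil)}\subseteq\frq^m$ for all $m$ and all $Z\subseteq X$ of type $(e,w,d)$. Similarly let $\delta(e,w,d)$ be the least integer $\delta\ge0$ such that always $\frq^{(a+b+\delta)}\subseteq\frq^{(a)}\frq^{(b)}$. We write $\asymp$ for equality up to absolute constant factors.

\begin{thmC}
Let $d\ge2$ and $\nu=\min\{e,w\}$.
\begin{itemize}
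\item[(i).] If $d\ge\nu^3$, then $1+\delta(e,w,d)\asymp\min\{\,e,\ \sqrt{\nu\log d}+\log d\,\}$.
\item[(ii).] If $\nu\le\log_2d$, for instance if $w=1$, then $c(e,w,d)\asymp\min\{e,\log d\}$.
\item[(iii).] For fixed integers $w\ge1$ and $a\ge2$, one has $c(e,w,a^e)\sim(1-\frac1a)\,e$ as $e\to\infty$.
\end{itemize}
\end{thmC}

\noindent We have not determined the order of $c(e,w,d)$ when $\nu$ is much larger than $\log d$: see Remark \ref{rem.open}.

The statements were suggested by combinatorics. For unions of coordinate subspaces, containment problems are covering problems for hypergraphs (cf.\ \cite{HT}). There the logarithm is familiar from the greedy bound for set covers \cite{Lov}, and $\sqrt{e\log d}$ from the discrepancy of a random coloring \cite{AS}.

The proof starts from the method of \cite{ELS} and \cite{DEL}, which amounts to extending a function from the diagonal of $X^r$ so that it lies in a suitable multiplier ideal. The error $e-1$ in \eqref{eq.Joh} is the discrepancy of the blow-up of $Z$. We cancel most of it by inserting an auxiliary divisor, pulled back from the Grassmannian of $(r-1)$-planes and very singular along the planes that meet $Z$. This costs nothing provided the divisor is klt on the Grassmannian, and K-semistability reduces its existence to a dimension count. The freedom to choose a structure compatible with the diagonal was exploited, for a different purpose, by Carvajal-Rojas and Smolkin \cite{CRS}. The use of barycenter inequalities for Okounkov bodies is borrowed from work on K-stability, for example \cite{Fuj2}, \cite{BJ}.

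In \S1 we prove the extension theorem and develop the tools for constructing the auxiliary divisor. Theorems A and B are deduced in \S2, and \S3 contains the examples behind Theorem C.

\section{Multiplier Ideals and the Grassmannian}

We refer to \cite[Chapter 9]{PAG} for multiplier ideals. An effective $\QQ$-divisor on a smooth variety is \emph{klt} if its multiplier ideal is trivial. This property is preserved by smooth pull-back.

Throughout this section $2\le r\le n$ are integers, and
\[ \kappa=n+1-r,\qquad V=\CC^{n+1},\qquad X=\CC^n\subseteq\PP^n . \]
Let $G$ be the Grassmannian of $(r-1)$-planes in $\PP^n$, with Pl\"ucker class $H$. Thus $-K_G=(n+1)H$. We identify $R_k=H^0(G,kH)$ with the space of polynomials $F(z_1,\dots,z_r)$ on $V^r$ that transform by $\det^k$ under $\GL_r$. Let $U\subseteq X^r$ be the open set of affinely independent tuples, $\pi:U\to G$ the map taking a tuple to its span, and $p_j:X^r\to X$ the projections.

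\begin{proposition}\label{prop.ext}
Let $\Gamma\sim_{\QQ}\kappa H$ be a klt divisor on $G$. Let $u\in\CC[X]$ be non-zero, and let $t_1,\dots,t_r$ be positive rational numbers with sum $1$. Then there is a polynomial $\tilde u\in\CC[X^r]$ such that $\tilde u(z,\dots,z)=u(z)$ and
\[ \tilde u|_U\ \in\ \JJ\Big(U,\ \pi^*\Gamma+\sum_j t_j\,p_j^*\dv(u)\Big). \]
\end{proposition}

\begin{proof}
Let $G'$ be the Grassmannian of $(r-1)$-dimensional vector subspaces of $\CC^n$, with tautological subbundle $\mathcal S$ and Pl\"ucker class $H'$. Put
\[ B=\{(z_1,\dots,z_r,P)\in X^r\times G' \mid z_j-z_1\in P\ \text{ for all } j\}. \]
The map $B\to X^r$ is projective, and is an isomorphism over $U$. Via $(z_1,P)$, the variety $B$ is the total space of $\mathcal S^{\oplus(r-1)}$ over $Y=X\times G'$. Suppressing pull-backs from the notation, we get
\[ K_B\sim-nH'+(r-1)H'=-\kappa H' . \]
Now $Y$ is open in the universal family of planes over $G$, so $(z_1,P)\mapsto z_1+P$ is a smooth map $Y\to G$. It pulls $H$ back to $H'$, and $B\to Y\to G$ extends $\pi$. Hence $K_B+\Gamma\sim_\QQ0$.

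The scheme-theoretic preimage in $B$ of the small diagonal is the zero section, of codimension $(r-1)^2$. Let $B'$ be its blow-up, with exceptional divisor $E$. Then $-E$ is nef over $X^r$, because $\OO_{B'}(-E)$ is generated by the ideal of the diagonal. Moreover $E\to G$ is smooth. Consider on $B'$ the divisor $\Theta=\Gamma+\sum t_jp_j^*\dv(u)$. Its support does not contain $E$, and
\[ -(K_{B'}+E+\Theta)\sim_\QQ-(r-1)^2E,\qquad \Theta|_E=\Gamma_E+\dv(u), \]
where the pull-back $\Gamma_E$ of $\Gamma$ to $E$ is klt.

Take a log resolution $\mu:B''\to B'$ of $E+\Theta$, let $E''$ be the proper transform of $E$, and set
\[ \Lambda=K_{B''/B'}+E''-\mu^*E-\lfloor\mu^*\Theta\rfloor . \]
Then $\Lambda-E''\sim K_{B''}+\lceil-\mu^*(K_{B'}+E+\Theta)\rceil$. The divisor being rounded up is nef over $X^r$, and it is relatively big because $B''\to X^r$ is birational. As $X^r$ is affine, relative Kawamata--Viehweg vanishing gives $H^1(B'',\Lambda-E'')=0$. On the other hand $E''$ does not occur in $\Lambda$, and by adjunction and the klt property
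\[ \Lambda|_{E''}=K_{E''/E}-\lfloor\mu^*\Gamma_E\rfloor-\dv(u)\ \ge\ -\dv(u). \]
So $u$ is a section of $\OO_{E''}(\Lambda)$, and it lifts to a section $\tilde u$ of $\OO_{B''}(\Lambda)$. Since $\Lambda\le K_{B''/B'}-\lfloor\mu^*\Theta\rfloor$, the function $\tilde u$ is a section of $\JJ(B',\Theta)$. In particular it is regular on $B'$, hence on $X^r$, and it has the required properties.
\end{proof}

The next point is that any sufficiently large linear series on $G$ provides a divisor $\Gamma$ as above. We use the following known fact. Being K\"ahler--Einstein, $G$ is K-semistable (see e.g.\ \cite{Ber}). By the criterion of Fujita \cite{Fuj} and Li \cite{Li}, every prime divisor $E$ over $G$, with log discrepancy $A(E)$, therefore satisfies
\begin{equation}\label{eq.Kss}
S(E):=\frac1{\vol(H)}\int_0^\infty\vol(H-xE)\,dx\ \le\ \frac{A(E)}{n+1}.
\end{equation}

\begin{lemma}\label{lem.klt}
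Let $\bigoplus W_k\subseteq\bigoplus R_k$ be a graded subalgebra with
\[ \liminf_{k\to\infty}\ \dim W_k/\dim R_k\ \ge\ 2/3 . \]
Then $\frac\kappa k\dv(F)$ is klt for some $k\ge1$ and some non-zero $F\in W_k$.
\end{lemma}

\begin{proof}
The base ideals $\frb_k$ of the $W_k$ form a graded family. Fix a prime divisor $E$ over $G$ and put
\[ \tau=\inf_k\frac{\ord_E(\frb_k)}k=\lim_k\frac{\ord_E(\frb_k)}k . \]
Let $\Omega$ be the Okounkov body of $H$ for a flag beginning with $E$ on a smooth model of $G$. By \cite{LM}, a subspace of $R_k$ has as many valuation vectors as its dimension, and those of $R_k$ fill all but a fraction $o(1)$ of the lattice points of $k\Omega$. The first coordinate of the valuation is $\ord_E$. Hence $S(E)$ is the first coordinate of the barycenter of $\Omega$, and $\Omega\cap\{x_1\ge\tau\}$ has at least $2/3$ of the volume of $\Omega$. Gr\"unbaum's inequality \cite{Gru} says that a closed half-space containing the barycenter of a convex body contains at least a fraction $\exp(-1)>1/3$ of its volume. Thus $\tau<S(E)\le A(E)/(n+1)$.

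Now fix a large integer $p$ with $\frac\kappa{n+1}+\frac\kappa p\le1$. Choose a multiple $k>\kappa$ of $p$ for which $\frj=\JJ(\frac pk\cdot\frb_k)$ is the asymptotic multiplier ideal $\JJ(\Vert\frb_p\Vert)$. By \cite[Theorem B]{ELS} one has $\frb_{mp}\subseteq\frj^m$ for all $m$. So for every $E$,
\[ \tfrac pk\ord_E(\frb_k)-A(E)\ <\ \ord_E(\frj)\ \le\ p\tau\ \le\ \tfrac{p}{n+1}A(E). \]
This gives $\frac\kappa k\ord_E(\frb_k)<A(E)$, i.e.\ $\JJ(\frac\kappa k\cdot\frb_k)=\OO_G$. Since $\kappa/k<1$, a general $F\in W_k$ has the same multiplier ideal \cite[9.2.26]{PAG}.
\end{proof}

It remains to count the conditions imposed by vanishing along the planes that meet a given variety. The answer involves the following function.

\begin{definition}\label{def.Phi}
For integers $e\ge r$ and $w\ge1$ put
\[ q=\min\{r,w+1\},\qquad\alpha=e-r+1,\qquad\beta=|w+1-r|+1 . \]
Give $[0,1]^q$ the probability density proportional to
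\begin{equation}\label{eq.density}
\prod_{i<j}(x_i-x_j)^2\ \prod_i x_i^{\alpha-1}(1-x_i)^{\beta-1},
\end{equation}
and let $\Phi_{r,e,w}(t)$ be the probability that $\min_ix_i\le t$.
\end{definition}

\begin{lemma}\label{lem.count}
Let $Z\subseteq\PP^n$ be an irreducible variety of dimension $w\ge1$, codimension $e\ge r$ and degree $d$, with affine cone $\hat Z\subseteq V$. Let $R_k^j\subseteq R_k$ be the subspace of polynomials of order $\ge j$ along $\hat Z\times V^{r-1}$. Then for $0<t<1$,
\[ \limsup_{k\to\infty}\ \frac{\dim\big(R_k/R_k^{\lceil tk\rceil}\big)}{\dim R_k}\ \le\ d\cdot\Phi_{r,e,w}(t). \]
\end{lemma}

\begin{proof}
Write $V=L\oplus N$ with $\dim N=e$ and $N\cap\hat Z=\{0\}$, and accordingly $z_i=(l_i,v_i)$. Then $M=\CC[\hat Z]$ is a finite torsion-free graded module of rank $d$ over $T=\CC[L]$. Hence it embeds in $T(g)^{\oplus d}$ for some integer $g\ge0$. At a general point $x=(x_L,x_N)$ of $\hat Z$, the tangent space is the graph of a linear map $\phi_x:L\to N$.

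For $F\in R_k^j$, let $P_F$ be the coefficient of $\epsilon^j$ in $F(x+\epsilon v_1,z_2,\dots,z_r)$, where $x\in\hat Z$ and $v_1\in N$. It is an element of
\[ M_{k-j}\otimes\CC[v_1,\dots,v_r,l_2,\dots,l_r]. \]
At a general $x$, the Taylor form of degree $j$ of $F(\,\cdot\,,z_2,\dots,z_r)$ factors through the normal space of $\hat Z$, which is isomorphic to $N$. So the kernel of $F\mapsto P_F$ is $R_k^{j+1}$.

For $i\ge2$ the polynomial $F$ is killed by $z_1\cdot\partial_{z_i}$ and by $z_i\cdot\partial_{z_1}$. Taking terms of lowest order at a general $x$ gives
\[ (x_L\cdot\partial_{l_i}+x_N\cdot\partial_{v_i})P_F=0,\qquad(v_i-\phi_xl_i)\cdot\partial_{v_1}P_F=0 . \]
Let $P$ be the part of $P_F$ of highest total degree in $v_2,\dots,v_r$. Then:
\begin{itemize}
\item[(a)] $x_L\cdot\partial_{l_i}P=0$ and $v_i\cdot\partial_{v_1}P=0$ for $i\ge2$;
\item[(b)] $P$ has degree $j$ in $v_1$, and transforms by $\det^k$ under the group $\GL_{r-1}$ acting on $z_2,\dots,z_r$.
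\end{itemize}
A filtered vector space has the same dimension as its associated graded space. Thus $\dim R_k^j/R_k^{j+1}$ is at most the dimension of the space of solutions of (a) and (b). These conditions involve only the $T$-module structure of $M$. So that dimension is at most $d\cdot\dim Q$, where $Q$ is the space of polynomials on $L^r\times N^r$, of degree $k-j+g$ in $l_1$, satisfying (a) and (b) with $l_1$ in place of $x_L$.

By the Cauchy formula, with $\Sch_\lambda$ denoting Schur functors,
\[ \CC[L^r\times N^r]=\bigoplus_{\mu,\lambda}\ \Sch_\mu L^*\otimes\Sch_\lambda N^*\otimes\big(\Sch_\mu\CC^r\otimes\Sch_\lambda\CC^r\big). \]
The subspace of $\Sch_\mu\CC^r$ killed by all the $l_1\cdot\partial_{l_i}$ is the irreducible $\GL_1\times\GL_{r-1}$-module of highest weight $(\mu_1;\mu_2,\dots,\mu_r)$. The subspace of $\Sch_\lambda\CC^r$ killed by all the $v_i\cdot\partial_{v_1}$ is the one of highest weight $(\lambda_r;\lambda_1,\dots,\lambda_{r-1})$. The character $\det^k$ of $\GL_{r-1}$ occurs in their tensor product once if $\mu_{r+1-i}=k-\lambda_i$ for all $i<r$, and otherwise not at all. Put
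\[ D_g(\lambda)=\dim\Sch_\lambda\CC^e\cdot\dim\Sch_{(k-\lambda_r+g,\,k-\lambda_{r-1},\,\dots,\,k-\lambda_1)}\CC^{w+1} \]
for $k\ge\lambda_1\ge\dots\ge\lambda_r\ge0$. We have shown that $\dim Q=\sum_{\lambda_r=j}D_g(\lambda)$. Summing over $j$, and using the Cauchy formula also for $R_k$, we obtain
\[ \dim R_k/R_k^{\lceil tk\rceil}\le d\sum_{\lambda_r<tk}D_g(\lambda),\qquad\dim R_k=\sum_\lambda D_0(\lambda). \]

Only the $\lambda$ whose first $r-q$ parts equal $k$ contribute. Write the remaining parts as $kx_1,\dots,kx_q$. By Weyl's formula, $D_g(\lambda)$ is a polynomial in $k$ and these parts. Up to constants and powers of $k$, the leading forms of its two factors are
\[ \prod_{i<j}(x_i-x_j)\prod_ix_i^{e-r}(1-x_i)^{r-q}\quad\text{and}\quad\prod_{i<j}(x_i-x_j)\prod_i(1-x_i)^{w+1-q}. \]
The constants and powers do not depend on $g$, and the product of these two expressions is \eqref{eq.density}. The Lemma follows by passing from Riemann sums to integrals.
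\end{proof}

To estimate $\Phi$, define for $0\le x<\alpha$ and $\beta\ge0$
\[ \psi_{\alpha,\beta}(x)=\int_0^x\Big(\frac y{\alpha-y}+\frac y{\beta+y}\Big)dy=-\alpha\log\Big(1-\frac x\alpha\Big)-\beta\log\Big(1+\frac x\beta\Big), \]
the last term being omitted if $\beta=0$. This function is convex and increasing in $x$, and decreasing in $\alpha$ and in $\beta$.

\begin{lemma}\label{lem.tail}
In the notation of Definition \ref{def.Phi}, let $0<x<\alpha$ and $t=(\alpha-x)/(\alpha+\beta)$.
\begin{itemize}
\item[(i).] If $r=2$, then $\Phi_{2,e,w}(t)\le\sqrt{12}\,\exp\big(-\frac12\psi_{\alpha,\beta}(x)\big)$.
\item[(ii).] For $0<\eta<1$ there is a constant $C(r,\eta)$ such that
\[ \Phi_{r,e,w}(t)\le C(r,\eta)\exp\big(-(1-\eta)\psi_{\alpha,\beta}(x)\big). \]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_q$ be independent $\mathrm{Beta}(\alpha,\beta)$ variables, and put $\Delta=\prod_{i<j}(\xi_i-\xi_j)$. By symmetry
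\begin{equation}\label{eq.union}
\Phi_{r,e,w}(t)\ \le\ q\cdot\EE\big[\Delta^2\,\mathbf 1_{\xi_1\le t}\big]\big/\,\EE[\Delta^2].
\end{equation}
Write $\xi_1=\gamma/(\gamma+\gamma')$, where $\gamma,\gamma'$ are independent Gamma variables of shapes $\alpha,\beta$. For $0<\theta<1/t$, Markov's inequality gives
\[ \Prob(\xi_1\le t)\le\EE\exp\big(\theta t\gamma'-\theta(1-t)\gamma\big)=(1-\theta t)^{-\beta}\big(1+\theta(1-t)\big)^{-\alpha}. \]
The choice $\theta=x/\big((\alpha+\beta)t(1-t)\big)$ yields $\Prob(\xi_1\le t)\le\exp(-\psi_{\alpha,\beta}(x))$.

If $r=2$ then $q=2$, and the right side of \eqref{eq.union} equals $\EE[(1+\zeta^2)\mathbf 1_{\xi_1\le t}]$, where $\zeta$ is $\xi_1$ normalized to have mean $0$ and variance $1$. As $\alpha,\beta\ge1$, the formula for the kurtosis of the Beta distribution gives
\[ \EE\zeta^4=3+6\,\frac{(\alpha-\beta)^2(\alpha+\beta+1)-\alpha\beta(\alpha+\beta+2)}{\alpha\beta(\alpha+\beta+2)(\alpha+\beta+3)}\le9 . \]
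So $\EE(1+\zeta^2)^2\le12$, and (i) follows from Cauchy--Schwarz.

In general the joint distribution of the $\xi_i$ is log-concave. For such a measure, the $L^p$ norm of a polynomial is at most its $L^2$ norm times a constant depending only on $p$ and the degree \cite{CW}. Thus (ii) follows from \eqref{eq.union} by H\"older's inequality with exponents $1/\eta$ and $1/(1-\eta)$.
\end{proof}

\section{Applications}

Theorems A and B are both cases of one criterion.

\begin{theorem}\label{thm.main}
Let $X\subseteq\PP^N$ be a smooth quasi-projective variety of dimension $n$. Let $Z\subsetneq X$ be reduced, with ideal sheaf $\frq$, and with components $Z_i$ of dimension $w_i\ge1$, codimension $e_i$ and degree $d_i$. Fix integers $2\le r\le n$ and $s\ge r-2$, and assume that
\begin{equation}\label{eq.crit}
\sum_{i\,:\,e_i>s+1}d_i\cdot\Phi_{r,e_i,w_i}\Big(\frac{e_i-1-s}{n+1-r}\Big)\ \le\ \frac13 .
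\end{equation}
Then for all $a_1,\dots,a_r\ge1$,
\[ \frq^{(a_1+\dots+a_r+rs)}\subseteq\frq^{(a_1)}\cdots\frq^{(a_r)} . \]
\end{theorem}

\begin{proof}
We first reduce to $X=\CC^n$. It suffices to check the inclusion at a closed point $x\in Z$, so we may discard the components not containing $x$. A general linear space of codimension $n+1$ in $\PP^N$ misses $\overline X$, the embedded tangent space to $X$ at $x$, and the join of $x$ with $\overline Z$, since all three have dimension $\le n$. Projection from it is a finite map $p:\overline X\to\PP^n$, \'etale at $x$, and the fibre of $\overline Z\to Z'=p(\overline Z)$ over $p(x)$ is the reduced point $x$. By Nakayama's lemma, $\overline Z\to Z'$ is an isomorphism near $p(x)$. Comparing completions, we see that the ideal of $Z'$ generates $\frq$ at $x$. Symbolic powers commute with \'etale pull-back, and $p(\overline{Z_i})$ has dimension $w_i$ and degree $\le d_i$. So we may replace $Z\subseteq X$ by the part of $Z'$ in an affine chart around $p(x)$.

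Now use the notation of \S1. Let $W_k\subseteq R_k$ consist of the polynomials of order at least $k(e_i-1-s)/\kappa$ along $\hat Z_i\times V^{r-1}$ for every $i$. These spaces form a graded subalgebra. The condition is vacuous unless $e_i>s+1$, in which case $e_i\ge r$ and Lemma \ref{lem.count} applies. By \eqref{eq.crit} and Lemma \ref{lem.klt}, there is an $F\in W_k$ for which $\Gamma=\frac\kappa k\dv(F)$ is klt. Each $p_j^{-1}(Z_i)$ meets $U$, and $F$ is symmetric up to sign. Hence $\pi^*\Gamma$ has multiplicity $\ge e_i-1-s$ along $p_j^{-1}(Z_i)$ for all $i$ and $j$.

Put $\ell=a_1+\dots+a_r+rs$, and let $u\in\frq^{(\ell)}$ be non-zero. Apply Proposition \ref{prop.ext} with $t_j=(a_j+s)/\ell$. Along $p_j^{-1}(Z_i)$, which has codimension $e_i$, the divisor appearing there has multiplicity at least
\[ (e_i-1-s)+(a_j+s)=e_i-1+a_j . \]
Computing on the blow-up of this subvariety at its generic point, we find that $\tilde u$ has order $\ge a_j$ along it (cf.\ \cite[9.3.5]{PAG}). Thus
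\[ \tilde u\ \in\ \bigcap_j\ \CC[X]^{\otimes(j-1)}\otimes\frq^{(a_j)}\otimes\CC[X]^{\otimes(r-j)}\ =\ \frq^{(a_1)}\otimes\dots\otimes\frq^{(a_r)}, \]
with tensor products over $\CC$. Restricting to the diagonal gives $u\in\frq^{(a_1)}\cdots\frq^{(a_r)}$.
\end{proof}

Symbolic and ordinary powers agree at isolated points of $Z$. In the next two proofs we may therefore assume that all $w_i\ge1$, and so that $n\ge2$.

\begin{proof}[Proof of Theorem A]
Take $r=2$, and consider a component with $e_i>s+1$. Here $\alpha=e_i-1$, $\beta=w_i$ and $\alpha+\beta=n-1$, so the argument of $\Phi$ in \eqref{eq.crit} is $(\alpha-s)/(\alpha+\beta)$. Put $\ell=\log(11d)$. From $s\ge2\sqrt{\nu\ell}+4\ell$ we get $s^2\ge4\ell(\nu+s)$. Since $\min\{\alpha,\beta\}\le\nu$, the integral defining $\psi$ shows that
\[ \psi_{\alpha,\beta}(s)\ \ge\ \frac{s^2}{2(\nu+s)}\ \ge\ 2\ell . \]
By Lemma \ref{lem.tail}(i), the sum in \eqref{eq.crit} is at most $\sqrt{12}/11<1/3$. This proves the first assertion. The second follows by taking $b=1$ and using induction on $m$.
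\end{proof}

\begin{proof}[Proof of Theorem B]
By definition $\psi_{e,w}(\sigma)=\log d$. By \eqref{eq.sigma}, $\sigma\ge\frac12\min\{e,\log d\}$, so $\sigma$ is large when $e$ and $d$ are. The integral formula also shows that for fixed $b\ge0$ and $0<\eta<1$ there is an $x_0(b,\eta)$ with
\begin{equation}\label{eq.compare}
\psi_{e,b}(x)\ge(1-\eta)\,\psi_{e,0}(x)\quad\text{whenever } x_0\le x<e .
\end{equation}

Choose $r_0\ge2$ and $0<\eta<1$ such that $\frac{r_0}{r_0-1}(1-\eta)^{-3}<1+\varepsilon$, and put
\[ x=\lceil(1-\eta)^{-3}\sigma\rceil,\qquad s=x+2r_0 . \]
We may suppose $n\ge r_0$, since otherwise \eqref{eq.ELS} with coefficient $n$ already suffices. We claim that \eqref{eq.crit} holds for $2\le r\le r_0$ once $e$ and $d$ are large in terms of $\varepsilon$.

Consider a component with $e_i>s+1$, and let $\alpha,\beta$ be as in Definition \ref{def.Phi}. Then $n+1-r=\alpha+w_i$ and $\beta\le\max\{w_i,r\}$. So
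\[ 0<\frac{e_i-1-s}{n+1-r}\le\frac{e_i-1-s+r}{\alpha+w_i+r}\le\frac{\alpha-x}{\alpha+\beta}, \]
and in particular $x<\alpha\le e$. Using monotonicity, then \eqref{eq.compare} with $b=r_0$ in case $w<r_0$, and finally convexity, we get
\[ \psi_{\alpha,\beta}(x)\ge\psi_{e,\max\{w,r_0\}}(x)\ge(1-\eta)\,\psi_{e,w}(x)\ge(1-\eta)^{-2}\log d . \]
By Lemma \ref{lem.tail}(ii), the sum in \eqref{eq.crit} is at most $C(r,\eta)\,d^{\,1-1/(1-\eta)}$. This proves the claim.

Theorem \ref{thm.main} now gives $\frq^{(m(1+s))}\subseteq\frq^m$ for $m\le r_0$, and
\[ \frq^{(a+r_0-1+r_0s)}\subseteq\frq^{r_0-1}\cdot\frq^{(a)}\quad\text{for all } a\ge1 . \]
By induction $\frq^{(\lceil cm\rceil)}\subseteq\frq^m$ for all $m$, where $c=1+\frac{r_0}{r_0-1}s$. For large $\sigma$ one has $c\le(1+\varepsilon)\sigma$, as required.

Finally, fix $w$ and any $0<\eta<1$. When $\sigma$ is large, convexity and \eqref{eq.compare} give
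\[ \psi_{e,0}\big((1-\eta)\sigma\big)\le(1-\eta)\,\psi_{e,0}(\sigma)\le\log d, \]
that is, $(1-\eta)\sigma\le e(1-d^{-1/e})$. With \eqref{eq.sigma} this proves the last assertion.
\end{proof}

\begin{example}
Let $I$ be the homogeneous ideal of any $d$ points in $\PP^e$. The affine cone has type $(e,1,d)$, so Theorem A gives $I^{(cm)}\subseteq I^m$ for all $m$, with $c=2s+1\le12\log(11d)$. Let $\frm$ be the irrelevant ideal. Euler's formula shows that $I^{(j+1)}\subseteq\frm I^{(j)}$, so if $c\le e$ then
\[ I^{(em)}\subseteq\frm^{(e-c)m}I^m\quad\text{for all } m\ge1 . \]
Harbourne and Huneke \cite{HaHu} conjecture this with exponent $(e-1)m$, and the exponent $m$ is obtained in \cite{BHM}.
\end{example}

\begin{remark}
Suppose that $11d\le\exp(e/32)$. Then $e\ge77$, and in Theorem A one has $2s+1\le(\frac1{\sqrt2}+\frac14)e+3\le e$. So Harbourne's containment $\frq^{(em-e+1)}\subseteq\frq^m$ holds for every $m\ge1$ and every $Z$ of type $(e,w,d)$, whatever its dimension.
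\end{remark}

\section{Sharpness}

We use two families of examples. The first is a grid with one point removed, whose relevant properties are well known (cf.\ \cite{AF}, \cite{BS}).

\begin{proposition}\label{prop.grid}
For integers $h\ge1$ and $a\ge2$ one has $c(h,1,a^h)\ge(1-\frac1a)\,h$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{0,\dots,a-1\}^h\subseteq\CC^h\subseteq\PP^h$, and let $I$ be the homogeneous ideal of $\Sigma\setminus\{0\}$. Put $f(t)=t(t-1)\cdots(t-a+1)$. By Lagrange interpolation,
\[ \sum_{z\in\Sigma}\frac{g(z)}{f'(z_1)\cdots f'(z_h)}=0\quad\text{whenever } \deg g<h(a-1). \]
So a form in $I$ that does not vanish at $0$ has degree $\ge h(a-1)$. Hence a form in $I^m$ that does not vanish at $0$ has degree $\ge mh(a-1)$.

Given $\ell\ge1$, choose a polynomial $u$ with $u(0)=1$ and of order $\ge\ell$ at the other points of $\Sigma$. Expand it in the basis $\prod z_i^{j_i}f(z_i)^{k_i}$, with $0\le j_i<a$, and delete the terms with $\sum k_i\ge\ell$. This preserves both properties, and leaves a polynomial of degree $\le a(\ell-1)+h(a-1)$. Its homogenization lies in $I^{(\ell)}$. Thus $I^{(\ell)}\subseteq I^m$ forces $a(\ell-1)\ge(m-1)h(a-1)$. Now let $m\to\infty$.
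\end{proof}

The second is the standard random construction of set systems with large discrepancy (cf.\ \cite{AS}).

\begin{proposition}\label{prop.disc}
Let $h$ be even, and let $t$ be an integer with $1\le t\le h/4$. If $d\ge2h(h+1)\exp(8t^2/h)$, then $\delta(h,h,d)\ge2t-1$.
\end{proposition}

\begin{proof}
Write $h=2p$. One has $\binom{2h}h\le(h+1)\binom hp^2$ and
\[ \binom hp\Big/\binom h{p-t}=\prod_{i=1}^t\frac{p+i}{p-t+i}\le\exp(4t^2/h). \]
So a random $h$-element subset of $\{1,\dots,2h\}$ meets a given one in exactly $p-t$ elements with probability
\[ \binom h{p-t}^2\Big/\binom{2h}h\ \ge\ \frac{\exp(-8t^2/h)}{h+1}\ \ge\ \frac{2h}d . \]
Since $4^h\exp(-2h)<1$, there are $h$-element subsets $T_1,\dots,T_d$ such that every $h$-element subset meets some $T_i$ in exactly $p-t$ elements.

Let $\frq=\bigcap_i(z_j\mid j\in T_i)\subseteq\CC[z_1,\dots,z_{2h}]$. It defines a subscheme of type $(h,h,d)$, and $u=z_1\cdots z_{2h}$ lies in $\frq^{(h)}$. In any factorization of $u$ into two monomials, one factor involves at most $h$ variables, and so is not in $\frq^{(p-t+1)}$. As all these ideals are monomial, $u\notin\big(\frq^{(p-t+1)}\big)^2$. Therefore $2(p-t+1)+\delta(h,h,d)>h$.
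\end{proof}

\begin{proof}[Proof of Theorem C]
Both $c$ and $\delta$ are non-decreasing in each argument, and $c\le1+\delta$ by induction on $m$. The upper bounds in (i) and (ii) follow from Theorem A and \eqref{eq.Joh}. Part (iii) follows from Theorem B and Proposition \ref{prop.grid}. The same Proposition, with $a=2$, gives
\[ 1+\delta(e,w,d)\ \ge\ c(e,w,d)\ \ge\ \tfrac12\min\{e,\lfloor\log_2d\rfloor\}. \]
This proves (ii). It also proves (i) when $\nu\le\log d$, or when $\nu$ is less than an absolute constant.

In the remaining case of (i), put $h=2\lfloor\nu/2\rfloor$. Since $\nu$ is large and $d\ge\nu^3$, we have $2h(h+1)\le d^{3/4}$. Since $\log d<\nu$, the integer $t=\lfloor\sqrt{h\log d/32}\rfloor$ lies between $1$ and $h/4$. Proposition \ref{prop.disc} gives $1+\delta(e,w,d)\ge2t\asymp\sqrt{\nu\log d}$.
\end{proof}

\begin{remark}\label{rem.open}
When $\log d$ is much smaller than $\nu$, we know only that $c(e,w,d)$ lies between constant multiples of $\log d$ and $\sqrt{\nu\log d}$. It is natural to ask whether $c(e,w,d)=O(\log d)$ in all cases. We can neither prove nor disprove this. By Theorem C(i), it cannot be obtained by lowering the constant $2s$ in Theorem A uniformly in $a$ and $b$. One would need an error term that improves when $a$ or $b$ is small.
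\end{remark}

\end{document}
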